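# Instability of all almost-highest water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every symmetric, monotone, irrotational gravity wave whose crest is close enough to stagnation is linearly unstable. The wave may be periodic, of finite or infinite depth, or solitary. The number of real unstable eigenvalues tends to infinity as the crest speed tends to zero. In a wide range these eigenvalues are simple and asymptotically geometric, with universal ratio $4.33\ldots$. We also prove that the almost-highest wave of Longuet-Higgins and Fox is unique, has infinitely many unstable modes, and determines the limits of the rescaled growth rates.

## 1. Introduction

### 1.1. Previous results

Tanaka [22] found numerically that steep Stokes waves are unstable to perturbations of their own period. Longuet-Higgins and Cleaver [16] and Longuet-Higgins and Tanaka [18] traced this to an instability of the flow near the crest, the "almost-highest wave" of [17]. Four unstable branches have now been computed [10, 13]. It has been conjectured that new unstable modes appear infinitely often as the highest wave is approached, with growth rates that diverge according to a universal power law [7, 13]. See [6] for a recent account.

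The rigorous results known to us are the following.

- Modulational instability is proved for waves of small amplitude [3, 4, 20].
- Plotnikov [21] and Buffoni, Dancer and Toland [5] proved that the Morse index of the *steady* problem is unbounded near the highest wave. This does not by itself give growing modes.
- Lin [15] proved that solitary waves are unstable on a sequence of parameter intervals approaching the highest wave. He assumed the unproved hypothesis that the branch has no secondary bifurcations.
- Dyachenko and Pelinovsky [9], and the same authors with Marangell [8], derived local normal forms for the birth of unstable eigenvalues at special waves, such as extrema of the energy. The coefficients are evaluated numerically.

We know of no unconditional proof that waves near the highest one are unstable.

### 1.2. Setting

Gravity is normalized to $1$. Let $z$ be the physical coordinate, $w=x+i\psi$ the complex potential in the moving frame, and $dw/dz=e^{\Omega}$. Write $\Omega=\tau+i\theta$ and $q=e^\tau$. Thus $q$ is the speed and $\theta$ is the downward inclination of the flow.

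A **wave** consists of $h,P\in(0,\infty]$ and a function $\Omega$, holomorphic in $-h<\psi<0$ and smooth up to the boundary, such that:

1. $\Omega(-\bar w)=\overline{\Omega(w)}$, $\Omega$ is $2P$-periodic if $P<\infty$, and $\theta=0$ on $\psi=-h$ if $h<\infty$.
2. $0\le\theta\le\pi/2$ for $0\le x<P$, and $\theta\not\equiv0$.
3. Bernoulli's law $(q^3)'=3\sin\theta$ holds on $\psi=0$.

This covers Stokes waves ($P<\infty$), solitary waves ($h<P=\infty$), and almost-highest waves ($h=P=\infty$). Put
$$q_c=q(0),\qquad L=\min(h,P),\qquad \varepsilon=q_cL^{-1/3}.$$
Stokes and solitary waves with arbitrarily small $\varepsilon$ exist [2, 11]. This is the only theorem on water waves that we use without proof.

Let $\nu$ be the normal displacement of the surface and $\phi$ the perturbation of the potential. For modes proportional to $e^{\lambda\cdot\text{time}}$, the linearized kinematic and dynamic conditions are
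$$\lambda\nu+\partial_s(q\nu)=\partial_n\phi,\qquad \lambda\phi+q\,\partial_s\phi+(\cos\theta-q^3\theta')\nu=0 .$$
The last coefficient is minus the normal derivative of the steady pressure. Since $\partial_s=q\partial_x$ and $\partial_n=q\partial_\psi$, the pair $U=(u,\phi)$ with $u=q\nu$ satisfies
$$A(\lambda)U:=\big(u'-N\phi,\ \phi'+Vu\big)+\lambda q^{-2}U=0,\qquad V=\frac{\cos\theta}{q^3}-\theta'. \tag{1.1}$$
Here $N=D\tanh(hD)$ with $D=-i\partial_x$, and $N=|D|$ if $h=\infty$.

If $P<\infty$, we fix a Floquet exponent $\xi$ and require $U(x+2P)=e^{i\xi}U(x)$. Co-periodic perturbations have $\xi=0$. Let $I=(-P,P)$ and $t=\int_0^xq^{-2}dx$. Let $X$ be the space $H^1(I,dt)$, with derivatives taken in $t$ and with the Floquet condition imposed. For Stokes and solitary waves this is the usual $H^1$ with an equivalent norm.

We call $\lambda$ an **eigenvalue** if (1.1) has a nonzero solution $U\in X^2$. It is **simple** if $U$ spans the kernel and $q^{-2}U$ is not in the range of $A(\lambda)$.

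### 1.3. Results

Define $\mu>0$ and $\gamma$ by
$$\mu\tanh\frac{\pi\mu}2=\frac1{\sqrt3},\qquad \gamma=e^{\pi/(3\mu)}.$$
Numerically, $\mu\approx0.714$ and $\gamma\approx4.33$.

**Theorem 1.** *There is an absolute constant $\sigma>0$ with the following property. For each $\vartheta\in(0,\pi/2)$ and $\eta>0$ there is $M$ such that, for every wave, every $\xi$, and every integer $j$ with*
$$ML^{-1/3}\le\Lambda_j:=\frac{\sigma\gamma^{-j}}{q_c}\le\frac1{Mq_c},$$
*the set $\{\gamma^{-1/2}\le|\lambda|/\Lambda_j\le\gamma^{1/2},\ |\arg\lambda|\le\vartheta\}$ contains exactly one eigenvalue $\lambda_j$. This eigenvalue is simple and satisfies $|\lambda_j/\Lambda_j-1|<\eta$. It is real if $\xi\in\{0,\pi\}$ or $P=\infty$.*

Counting the admissible $j$ gives the following.

**Corollary.** *There is an absolute constant $C$ such that every Stokes or solitary wave has at least*
$$\frac{3\mu}{\pi}\log\frac1\varepsilon-C$$
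*simple positive eigenvalues, with co-periodic or square-integrable eigenfunctions respectively. In particular, all such waves with $\varepsilon$ below an absolute constant are linearly unstable.*

**Theorem 2.** *There is exactly one wave $\Omega_*$ with $h=P=\infty$ and $q_c=1$. Every wave with $\varepsilon\le1$ satisfies*
$$\int_0^\infty\big|\theta(x)-\theta_*(x/q_c^3)\big|^2\,\frac{dx}{x^2}\le\frac CL. \tag{1.2}$$

**Theorem 3.** *The set $\Sigma_*$ of eigenvalues of $\Omega_*$ in $\operatorname{Re}\lambda>0$ is discrete in that half-plane. It contains simple positive eigenvalues $\sigma_j\sim\sigma\gamma^{-j}$, $j\to\infty$. Along any sequence of waves with $\varepsilon\to0$, with arbitrary Floquet exponents, every point of $\Sigma_*$ is a limit of rescaled eigenvalues $q_c\lambda$, and these have no other limit points in $\operatorname{Re}\lambda>0$. In particular, $q_c\lambda_j\to\sigma_j$ for each fixed large $j$. Finally, if $\varepsilon\le1$, all eigenvalues with $|\arg\lambda|\le\vartheta<\pi/2$ satisfy $|\lambda|\le C_\vartheta/q_c$.*

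Under the formal relation $s_{\max}-s\propto q_c^2$ of [17] for the steepness $s$, the law $\lambda_j\sim\sigma_j/q_c$ is the power law proposed in [13]. We do not prove nonlinear instability, describe the spectrum near the imaginary axis, or compute the threshold for $\varepsilon$.

### 1.4. Method

The key idea comes from Kozlov and Lokharu [14], who studied a static self-adjoint problem on the extreme wave. At the $120^\circ$ corner that problem has a plane of log-oscillating solutions, which carries a symplectic form. Choosing a line in this plane gives a self-adjoint extension. Dilation rotates the plane, so matching the chosen line to a decaying solution produces a geometric sequence of simple eigenvalues.

We apply this mechanism to the non-self-adjoint problem (1.1) on a smooth wave. We must show that the rounded crest selects a line (Sections 2 and 4). We must also show, without explicit solutions, that decay away from the crest selects exactly one line (Section 6).

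**Conventions.** All waves below have $\varepsilon\le1$. Constants do not depend on the wave or on $\xi$. The scaling
$$w\mapsto\alpha^3w,\qquad q\mapsto\alpha q,\qquad \lambda\mapsto\lambda/\alpha$$
preserves the problem and $\varepsilon$. We write $S=q^3$. The subscript $0$ refers to the Stokes corner, for which
$$S_0=\tfrac32|x|,\qquad \theta_0=\tfrac\pi6\operatorname{sgn}x,\qquad V_0=\frac1{\sqrt3|x|},\qquad h=P=\infty .$$

## 2. The steady flow near the crest

For $f$ on $(0,\infty)$ put
$$\hat f(s)=\int_0^\infty f\,x^{-s-1}dx,\qquad \|f\|_\beta^2=\int_0^\infty|f|^2x^{-1-2\beta}dx .$$
The Mellin transform identifies the corresponding space $\mathcal L_\beta$ with $L^2(\operatorname{Re}s=\beta)$. We identify even and odd functions with their restrictions to $(0,\infty)$.

Let $\mathcal H$ be the Hilbert transform, with kernel $1/(\pi x)$, so that $|D|=\mathcal H\partial_x$. Its Mellin multiplier is $-\tan(\pi s/2)$ on even functions for $|\operatorname{Re}s|<1$, and $\cot(\pi s/2)$ on odd functions for $-2<\operatorname{Re}s<0$. Let $\mathcal Mf=x^{-1}\int_0^xf$. For $|\beta|\le1/2$ we have
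$$\|\mathcal Hf\|_\beta\le\|f\|_\beta\quad(f\text{ even}),\qquad \|\mathcal Mf\|_\beta\le\frac{\|f\|_\beta}{1+\beta}. \tag{2.1}$$
The second inequality is Hardy's. Finally, put $K(x,y)=\log\frac{x+y}{|x-y|}$. For even $f$, integration by parts gives $-\mathcal Hf(x)=\frac1\pi\int_0^\infty K(x,y)f'(y)\,dy$.

**Lemma 4.** *Every wave satisfies*
$$S(x)\asymp q_c^3+\min(|x|,L),\qquad |\Omega^{(j)}(x)|\le C_jS(x)^{-j}\qquad(x\in I,\ j\ge1). \tag{2.2}$$
*For finite $\ell\le L$ and all $x>0$,*
$$\theta(x)=\frac1\pi\int_0^\ell K(x,y)\tau'(y)\,dy+O\big(\min(1,x/\ell)\big). \tag{2.3}$$

*Proof.* On the surface, $\theta_\psi=\tau'=\sin\theta/S$. By Hopf's lemma, $\theta>0$ there for $0<x<P$.

Apply Green's identity in $(0,\ell)\times(-\ell,0)$ to $\theta$ and $v=\sin(\pi x/\ell)\sinh(\pi(\psi+\ell)/\ell)$. Since $\theta\ge0$, the integrals over the top side satisfy $\int v\theta_\psi\le\int\theta v_\psi$. Hence
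$$\frac2{\pi S(\ell)}\le\frac\pi\ell\coth\pi.$$
So $S(x)\ge c_0x$ on $(0,L)$ for an absolute $c_0\in(0,1)$.

Also $S\le q_c^3+3|x|$. For the first part of (2.2) it remains to show $S\le11h$ when $L=h<\infty$. We may assume $S(x_1)=2h$ for some $x_1>0$ with $x_1+h<P$. The function $J(x)=\int_{-h}^0(\psi+h)\theta\,d\psi$ takes values in $[0,h^2]$ on $(0,P)$, and on $[x_1,P)$
$$J''=\theta-h\sin\theta/S\ge S'/6\ge0.$$
There $J$ is nonincreasing, because either $J(P)=0$, or $P=\infty$ and $J$ is bounded. Convexity gives $J'(x_1+h)\ge-h$. Thus $S\le S(x_1+h)+6h\le11h$.

For the derivative bounds, scale so that $S(x)=1$. In the half-disc of radius $1/12$ about $x$, the harmonic function $\theta$ is bounded. On the diameter, $\theta_\psi=\sin\theta/S$, $S'=3\sin\theta$ and $3/4\le S\le5/4$. Hölder and then Schauder estimates bound all derivatives in a smaller half-disc.

For (2.3), consider
$$\frac1\pi\int_0^\ell\log\frac{|w+y|}{|w-y|}\,\tau'(y)\,dy .$$
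This harmonic function is odd in $x$. It is uniformly bounded because $0\le\tau'\le C/y$, and it has the same Neumann data as $\theta$ on $(-\ell,\ell)$. Its difference from $\theta$ reflects to a bounded harmonic function in $|w|<\ell$ that vanishes on $x=0$. A gradient estimate gives (2.3). ∎

Let $\mathcal N$ be the scale-invariant set of pairs $(S,\theta)$ of continuous functions on $(0,\infty)$ such that
$$0\le\theta\le\frac\pi2,\quad S'=3\sin\theta,\quad S\ge c_0x,\quad \theta(x)=\frac1{3\pi}\int_0^\infty K(x,y)\,d\log S(y). \tag{2.4}$$
It contains the corner. By Lemma 4 and dominated convergence, any sequence of waves with $L\to\infty$ and bounded $q_c$ has a subsequence converging locally uniformly to an element of $\mathcal N$.

The next inequality makes (2.4) a contraction.

**Lemma 5.** *There is $c>1$ such that $S(x)\ge cx$ for all elements of $\mathcal N$. There is $\delta_0>0$ such that every wave satisfies $S(x)\ge x$ on $(0,\delta_0L)$.*

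*Proof.* Let $c=\inf_{\mathcal N}S(1)$. In the variable $\log x$, the function $\theta$ is the convolution of a fixed integrable kernel with a uniformly bounded function. By the Arzelà–Ascoli theorem the infimum is attained. By scaling, $S(y)\ge cy$ throughout $\mathcal N$. A minimizer therefore satisfies
$$S(1)=c,\qquad 3\sin\theta(1)=S'(1)=c.$$

Suppose $c\le1$, and let $0<x\le1$. For $y>1$, the kernel $K(x,y)$ decreases to zero and $\log(S(y)/S(1))\ge\log y$. Integration by parts gives
$$\int_1^\infty K\,d\log S\ge\int_1^\infty K\,\frac{dy}y=2\sum_{n\ge0}\frac{x^{2n+1}}{(2n+1)^2}.$$
The right side is at least $2x$, and equals $\pi^2/4$ at $x=1$.

Let $a=\inf_{0<y\le1}\sin\theta(y)/y\in[0,1]$. Since $S\le1$ on $(0,1)$,
$$\int_0^1K\,d\log S\ge3a\int_0^1yK\,dy=3a\Big(x+\frac{1-x^2}2\log\frac{1+x}{1-x}\Big)\ge3ax.$$
Therefore
$$\theta(x)\ge\Big(\frac2{3\pi}+\frac a\pi\Big)x,\qquad \theta(1)\ge\frac\pi{12}+\frac a\pi .$$
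By concavity of the sine, $a\ge\sin\big(\frac2{3\pi}+\frac a\pi\big)$. Starting from $a\ge0$, this gives $a>0.21$ and then $a>0.27$. Hence $\theta(1)>0.347$, so $c=3\sin\theta(1)>1$, a contradiction.

If the second assertion failed, there would be waves with $S_n(x_n)<x_n$ and $x_n/L_n\to0$. Rescaling to $x_n=1$ and passing to the limit would give an element of $\mathcal N$ with $S(1)\le1$. ∎

**Proof of Theorem 2.** For existence, take waves with $\varepsilon\to0$, rescale to $q_c=1$, and pass to a limit $\Omega_*$ using Lemma 4 and interior estimates. This limit goes back to McLeod [19].

Write $\Omega_*^\epsilon$ for $\Omega_*$ rescaled to crest speed $\epsilon$. Given a wave with $q_c=\epsilon$ and a finite $\ell\le\delta_0L$, put
$$d=\theta-\theta_*^\epsilon,\qquad e(x)=(\tau-\tau_*^\epsilon)(\min(|x|,\ell)).$$
We have $|S-S_*^\epsilon|\le3\int_0^x|d|$. Lemma 5 then gives $|e|\le\mathcal M|d|$ on $(0,\ell)$, and so $|e|\le\pi$ everywhere. By (2.3), $d=-\mathcal He+O(\min(1,x/\ell))$. Now (2.1) yields
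$$\|d\|_{1/2}\le\tfrac23\|d\|_{1/2}+C\ell^{-1/2}.$$
The left side is finite, since $d$ is bounded, smooth and odd. This proves (1.2). If $L=\infty$, letting $\ell\to\infty$ gives uniqueness. ∎

Related uniqueness theorems, for flows with $q_c=0$, are in [1] and, with computer assistance, in [12].

**Lemma 6.** *Let $\epsilon=q_c$ and $r=\epsilon^3+|x|$. For $|x|\le L$,*
$$|S-S_*^\epsilon|/r+r\,|V-V_*^\epsilon|\le C(r/L)^{1/4}. \tag{2.5}$$
*There is $\delta\in(0,1/4)$ such that, for $|x|\ge1$,*
$$|S_*/S_0-1|+|x|\,|V_*-V_0|\le C|x|^{-\delta}. \tag{2.6}$$

*Proof.* By (1.2), the mean square of $d$ on an interval of length comparable to $r$ about $x$ is $O(r/L)$. Rescale this interval to unit length. Then (2.2) and the inequality $\|f\|_{C^1}\le C\|f\|_{L^2}^{1/2}\|f\|_{H^3}^{1/2}$ give $|d|+r|d'|\le C(r/L)^{1/4}$. This implies (2.5).

For (2.6), put instead $d=\theta_*-\theta_0$ and $e=\frac13\log(S_*/S_0)$. Then $d=-\mathcal He$, and by Lemma 5
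$$|e|\le e_0+c^{-1}\mathcal M|d|,\qquad e_0=\tfrac13\log(1+1/x).$$
So $e=\omega_1\big(e_0+c^{-1}\mathcal M(\omega_2d)\big)$ for functions with $|\omega_i|\le1$. We obtain a linear equation $d=Td+f$, where
$$T=-c^{-1}\mathcal H\omega_1\mathcal M\omega_2,\qquad f=-\mathcal H(\omega_1e_0).$$
Choose $\delta\in(0,1/4)$ with $c(1-2\delta)>1$. By (2.1), $T$ is a strict contraction on both $\mathcal L_{2\delta}$ and $\mathcal L_{-2\delta}$, and $f\in\mathcal L_{-2\delta}$. The bounded function $d$ lies in the sum of these spaces, so $T^nd\to0$. Hence $d=\sum T^nf\in\mathcal L_{-2\delta}$. The same interpolation gives $|d|+x|d'|\le Cx^{-\delta}$ for $x\ge1$, and (2.6) follows. ∎

## 3. Uniform operator bounds

Let $Y=L^2(I,q^2dx)$, so that $\|f\|_X^2=\|f'\|_Y^2+\|q^{-2}f\|_Y^2$. Multiplication by $q^2$ is an isometry from $Y$ to $L^2(dt)$, and
$$q^2(\partial_x+\lambda q^{-2})=\partial_t+\lambda.$$
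Thus $\partial_x+\lambda q^{-2}:X\to Y$ is an isomorphism for $\operatorname{Re}\lambda>0$. Here and below, bounds are uniform for $\lambda$ in compact subsets of this half-plane.

Write $N=\mathcal T\partial_x$. The operator $\mathcal T$ has symbol $-i\tanh(hk)$, and its convolution kernel on $I$ is
$$k(x)=\sum_ne^{-in\xi}k_h(x+2Pn),\qquad k_h(x)=\frac1{2h\sinh(\pi x/2h)},\qquad k_\infty(x)=\frac1{\pi x}.$$
The sum is symmetric, and only $n=0$ occurs if $P=\infty$. We have
$$|k(x)|\le\frac{Ce^{-|x|/L}}{|x|}\quad(|x|\le P),\qquad \Big|k'(x)+\frac1{\pi x^2}\Big|\le C\min(L^{-2},x^{-2})\quad(|x|\le\tfrac32P). \tag{3.1}$$
These bounds follow by termwise estimation, except for the first one when $h>P$. In that case replace $k_h(x+2Pn)$ by $k_h(2Pn)$ for $n\ne0$, with total error $O(1/P)$. The remaining sum $\sum_{n\ge1}k_h(2Pn)\sin n\xi$ is $O(1/P)$ by Abel summation. Indeed, $nk_h(2Pn)$ is nonincreasing, and the partial sums of $\sum n^{-1}\sin n\xi$ are uniformly bounded.

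**Lemma 7.** *The operator $\mathcal T$ is uniformly bounded on $Y$, for all waves and for the corner.*

*Proof.* It has norm at most one on $L^2(I,dx)$. Let $\Delta$ be the distance from $x$ to $y$ modulo $2P$. Since $|S'|\le3$, the kernel of $q\mathcal Tq^{-1}-\mathcal T$ is bounded by
$$Ce^{-\Delta/L}\,q(y)^{-1}\max(q(x),q(y))^{-2}.$$
For $|x|,|y|\le L$ this is at most $C|y|^{-1/3}\max(|x|,|y|)^{-2/3}$. That kernel is bounded on $L^2$ by Schur's test with $|y|^{-1/2}$. For the other pairs, scale to $L=1$. The kernel is then at most $Ce^{-\Delta}(1+|y|^{-1/3}1_{|y|<1})$, which is the sum of an integrable convolution kernel and a Hilbert–Schmidt kernel. ∎

Consequently:

**(T)** If the term $Vu$ is omitted, $A(\lambda)$ is a triangular isomorphism $X^2\to Y^2$, and it and its inverse are uniformly bounded.

By (2.2),
$$\|Vu\|_Y\le C\|q^{-3}u\|_Y=C\|u/q\|_{L^2(dt)}. \tag{3.2}$$
If $L\ge1$, then $q\ge C^{-1}\min(|t|,1)$. By Hardy's inequality, the right side of (3.2) is at most $C\|u\|_X$ when $u(0)=0$. Thus $A(\lambda)$ is uniformly bounded on
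$$\mathcal X=\{(u,\phi)\in X^2:\ u(0)=0\}.$$
This holds for the corner as well.

Throughout, $\chi\in C_c^\infty(\mathbb R)$ is real, even, and equal to $1$ near $0$. Consider waves with $q_c\le1$ and $L_n\to\infty$, allowing $L_n=\infty$. On $I_n$,
$$q_n^2\le C(1+|x|)^{2/3},\qquad q_n^{-2}\le C(1+|x|^{-2/3}). \tag{3.3}$$
Put $R_nf=N_nf-|D|(1_{I_n}f)$. By (3.1) and (3.3),
$$\|R_n(\chi f)\|_{Y_n}+\|\chi R_nf\|_{Y_n}\le o(1)\|f\|_\infty. \tag{3.4}$$
So, up to such errors, the commutator $[A_n(\lambda),\chi]$ is
$$\mathcal C(u,\phi)=\big(\chi'u-[|D|,\chi]\phi,\ \chi'\phi\big).$$
The operator $[|D|,\chi]$ is bounded on $L^2(\mathbb R)$. Its kernel is $O(|x-y|^{-2})$ and vanishes unless $x$ or $y$ lies in $\operatorname{supp}\chi$. Hence:

**(C)** If $U_n\to U$ boundedly and almost everywhere, then $\mathcal CU_n\to\mathcal CU$ in $L^2((1+|x|)^{2/3}dx)^2$.

## 4. The static problem at the rounded crest

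For $0<\beta<1/3$ let $\mathcal Y_\beta=L^2(\mathbb R,(1+|x|)^{1-2\beta}dx)$. The weight is in the Muckenhoupt class $A_2$, so $\mathcal H$ is bounded on $\mathcal Y_\beta$. If $f\in\mathcal Y_\beta$ and $u=\int_0^xf$, then $u=O((1+|x|)^\beta)$, and $u/(1+|x|)\in\mathcal Y_\beta$ by Hardy's inequality. For $0\le\kappa\le1$ define
$$B_*^\kappa f=f+\kappa\,\mathcal H\Big(V_*\int_0^xf\Big),$$
and define $B_0^\kappa$ in the same way with $V_0$.

**Proposition 8.** *The operator $B_0^\kappa$ is invertible on $L^2(|x|^{1-2\beta}dx)$, and $B_*^1$ is invertible on $\mathcal Y_\beta$.*

*Proof. The corner.* For odd and even $f$ respectively, $B_0^\kappa$ multiplies $\widehat{xf}(s)$ on $\operatorname{Re}s=\beta$ by
$$m_1(s)=1+\frac{\kappa\cot(\pi s/2)}{\sqrt3\,s},\qquad m_2(s)=1-\frac{\kappa\tan(\pi s/2)}{\sqrt3\,s}.$$
At a zero of either function, $s^2$ is an eigenvalue of the self-adjoint problem $-y''=s^2y$ on $(0,\pi/2)$, with $y'(\pi/2)=\kappa y(\pi/2)/\sqrt3$ and a Neumann or Dirichlet condition at $0$. So all zeros are real or imaginary. Moreover, $m_1>0$ on $(0,1)$, $m_2>0$ on $(0,1/3)$, and both tend to $1$ as $|\operatorname{Im}s|\to\infty$. This proves the first assertion. Note also that for $\kappa=1$ the only zeros of $m_1$ in $|\operatorname{Re}s|<1$ are the simple zeros $\pm i\mu$.

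*The index.* Suppose $f_n\rightharpoonup0$ and $B_*^\kappa f_n\to0$ in $\mathcal Y_\beta$. Then $\int_0^xf_n\to0$ locally uniformly. Since $[\mathcal H,\chi]$ is Hilbert–Schmidt on $\mathcal Y_\beta$, it follows that $f_n\to0$ in $L^2_{\rm loc}$. By (2.6), $g_n=1_{|x|>1}f_n$ then satisfies $B_0^\kappa g_n\to0$ in $\mathcal Y_\beta$. The first assertion gives $g_n\to0$, so $f_n\to0$.

Thus $B_*^\kappa$ has closed range and finite-dimensional kernel for all $\kappa\in[0,1]$. By homotopy its index is zero.

*The kernel.* Let $u$ be real, with $u(0)=0$, $u'\in\mathcal Y_\beta$ and $B_*^1u'=0$. We drop the stars. Let $\phi$ be a real primitive of $-Vu$, so that $u'=\mathcal H\phi'$. By (2.2) and induction, $u'$ and $\phi'$ lie in every Sobolev space $H^m(\mathbb R)$. Hence $\Phi=\phi-iu$ extends holomorphically to the lower half-plane, smoothly up to the boundary, with bounded derivative.

Lemma 4 and interior gradient estimates give $\Omega'=O((1+|w|)^{-1})$. Therefore
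$$Z=\Phi'-\Phi\Omega'$$
is bounded and holomorphic. (It is the variation of $\Omega$ induced by $\Phi$; compare the change of unknown in [21].) On the real axis,
$$\operatorname{Re}Z=-\frac{u\cos\theta+\phi\sin\theta}{S},\qquad \operatorname{Im}Z=-u'-\phi\theta'+u\tau'.$$
Differentiating and using $\phi'=-Vu$, we find
$$(S\operatorname{Re}Z)'=\cos\theta\,\operatorname{Im}Z. \tag{4.1}$$

We have $\operatorname{Re}Z(0)=0$. Since $\theta'(0)>0$ by (2.4), we can choose $\phi(0)$ so that $Z(0)=0$. Then $Z/w$ belongs to the Hardy space of the half-plane, so $\int_{\mathbb R}(Z/x)^2dx=0$. On the other hand, (4.1) and Lemma 5 give $|\operatorname{Re}Z|\le\mathcal M|\operatorname{Im}Z|$ on each half-line. By (2.1),
$$\int_{\mathbb R}\frac{(\operatorname{Im}Z)^2}{x^2}\,dx=\int_{\mathbb R}\frac{(\operatorname{Re}Z)^2}{x^2}\,dx\le\frac49\int_{\mathbb R}\frac{(\operatorname{Im}Z)^2}{x^2}\,dx.$$
So $Z=0$, and $\Phi$ is a multiple of $e^\Omega$. On the real axis, $\Phi=O(|x|^\beta)$ at infinity, whereas $|e^\Omega|\ge|x|^{1/3}$. Thus $\Phi=0$. ∎

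Let $\mathcal E$ be the span of the two log-oscillating pairs
$$E_\pm=|x|^{\pm i\mu}\Big(1,\ \pm\frac{i\operatorname{sgn}x}{\sqrt3\,\mu}\Big).$$
They solve $A_0(0)E=0$ on $\mathbb R\setminus\{0\}$. Indeed, for imaginary $s\neq0$, harmonic extension in polar coordinates gives $|D|(\operatorname{sgn}x\,|x|^s)=s\cot(\pi s/2)\operatorname{sgn}x\,|x|^{s-1}$.

**Lemma 9.** *Let $a\in\mathbb R$ and let $b\in C_c^\infty(\mathbb R)$ be real and even. There is a smooth, bounded, real $U=(u,\phi)$ such that*
$$A_*(0)U=(0,b),\qquad u(0)=a,$$
*and $U-E\to0$ as $|x|\to\infty$ for some real $E\in\mathcal E$.*

*Proof.* By Proposition 8, the equation $u'=\mathcal H(b-V_*u)$ has a unique solution with $u(0)=a$ and $u'\in\mathcal Y_\beta$. By uniqueness it is real, even, and independent of $\beta$. Put $\phi=\int_0^x(b-V_*u)$. Smoothness follows as above.

For $x\ge0$ let $p=xb-(xV_*-1/\sqrt3)u$. This function is smooth, $p(0)=a/\sqrt3$, and $p=O(x^{-\delta/2})$ at infinity, by (2.6) and the choice $\beta=\delta/2$. We have $x\phi'+(u-a)/\sqrt3=p-p(0)$. For $0<\operatorname{Re}s<1/3$, and with $\kappa=1$, the equations become
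$$\widehat{u-a}=\cot(\pi s/2)\,\hat\phi,\qquad s\,m_1(s)\,\hat\phi=-\frac a{\sqrt3\,s}+\big(p-p(0)1_{(0,1)}\big)^{\wedge}(s).$$
The last term is holomorphic in $-\delta/2<\operatorname{Re}s<1$. In closed substrips it is bounded, and it is square integrable on vertical lines.

Since $s\,m_1(s)\sim s$ at infinity, the inversion integrals for $\phi$ and $u-a$ converge absolutely and may be moved to $\operatorname{Re}s=-\delta/4$. At $s=0$, $\hat\phi$ is regular and $\widehat{u-a}$ has residue $-a$. At $s=\pm i\mu$ we have $\cot(\pi s/2)=-\sqrt3s$, so the residues there give multiples of $E_\pm$. Hence $U=E+O(|x|^{-\delta/4})$. ∎

Let $U^{\rm in}$ be the solution with $a=1$ and $b=0$, and let $E^{\rm in}$ be its asymptotic part. We show in Lemma 12 that $E^{\rm in}\ne0$.

## 5. Compactness

Consider waves with $L_n\to\infty$ and crest speeds $\epsilon_n$, in one of two cases.

- **Case I:** $\epsilon_n\to0$. We work in $\mathcal X_n$, and the limit operator is $A_\infty=A_0$ on $\mathcal X_0$.
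- **Case II:** $\epsilon_n=1$. We work in $X_n^2$, and the limit operator is $A_\infty=A_*$ on $X_*^2$.

**Lemma 10.** *Let $\lambda_n\to\lambda$ with $\operatorname{Re}\lambda>0$, and let $U_n$ be bounded in these spaces.*

*(a) A subsequence converges boundedly and locally uniformly to an element $U$ of the limit space. Along it, $A_n(\lambda_n)U_n\to A_\infty(\lambda)U$ in distributions on $\mathbb R\setminus\{0\}$.*

*(b) If $U=0$ and $\|A_n(\lambda_n)U_n\|_{Y_n^2}\to0$, then $\|U_n\|_{X_n^2}\to0$ along this subsequence.*

*(c) For large $n$, the operator $A_n(\lambda_n):X_n^2\to Y_n^2$ is Fredholm of index zero.*

*Proof.* (a) Sobolev's inequality in $t$ bounds $\|U_n\|_\infty$, and (3.3) gives equicontinuity. The limit lies in the stated space by lower semicontinuity. The coefficients converge away from $0$ by Lemma 6. The nonlocal term converges by (3.4), because $|D|\zeta$ is integrable for every test function $\zeta$.

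(b) Take $\chi=1$ on $[-R,R]$. By (3.4) and (C), both $A_n(\lambda_n)(\chi U_n)$ and $A_n(\lambda_n)((1-\chi)U_n)$ tend to zero in $Y_n^2$.

By (3.2), for large $n$ multiplication by $V_n$ has norm $O(R^{-1/3})$ on functions supported in $|x|\ge R$. For large fixed $R$, (T) therefore gives $(1-\chi)U_n\to0$ in $X_n^2$.

In Case II, $V_n\chi u_n\to0$ in $Y_n$, and (T) finishes the proof.

In Case I, write $\chi U_n=(v_n,\varphi_n)$. The following terms tend to zero in $Y_n$:

- $q_n^{-2}\chi U_n$, by (3.3);
- $(N_n-|D|)\varphi_n$, by (3.4);
- $(V_n-V_*^{\epsilon_n})v_n$, by (2.5) and Hardy's inequality.

Outside $I_n$ we have $|D|\varphi_n=o(1)x^{-2}$. Hence
$$f_n=v_n'-\mathcal H\varphi_n',\qquad g_n=\varphi_n'+V_*^{\epsilon_n}v_n$$
tend to zero in $L^2(\mathbb R,(\epsilon_n^3+|x|)^{2/3}dx)$. Now
$$v_n'+\mathcal H(V_*^{\epsilon_n}v_n)=f_n+\mathcal Hg_n,\qquad v_n(0)=0.$$
Proposition 8 with $\beta=1/6$, rescaled, gives $v_n'\to0$ in the same norm. Then $\varphi_n'\to0$ by Hardy's inequality. This proves (b).

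(c) Multiplication by $\chi V_n$ is compact and multiplication by $(1-\chi)V_n$ is small. Apply (T). ∎

## 6. The time-dependent problem at the corner

Define the bilinear pairing
$$[(f,g),(u,\phi)]=\int_{\mathbb R}\big(f(x)\phi(-x)+g(x)u(-x)\big)\,dx .$$
Since $q$ and $V$ are even, both $A(0)$ and multiplication by $q^{-2}$ are formally symmetric for this pairing.

Following [14], we enlarge the domain to
$$\mathcal D=\mathcal X_0\oplus\chi\mathcal E .$$
This space is independent of $\chi$ and invariant under dilations. We call $E$ the *singular part* of $W+\chi E$. We let $A_0(\lambda)$ act in distributions on $\mathbb R\setminus\{0\}$. Then
$$A_0(\lambda)(\chi E)=\mathcal CE+\lambda q_0^{-2}\chi E\in Y_0^2.$$
The antisymmetric form
$$\mathfrak w(U,Z)=[A_0(\lambda)U,Z]-[A_0(\lambda)Z,U]$$
is continuous on $\mathcal D$ and independent of $\lambda$.

The form vanishes when $Z\in\mathcal X_0$. For $Z\in C_c^\infty(\mathbb R\setminus\{0\})^2$ this is the definition of the distribution $A_0(\lambda)U$. These $Z$, together with $(0,\chi)$, span a dense subspace of $\mathcal X_0$. By antisymmetry it remains to check that $\mathfrak w(\chi E,(0,\chi))=0$, and at $\lambda=0$ both terms vanish by parity.

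Thus $\mathfrak w$ depends only on singular parts:
$$\mathfrak w(E,E')=[\mathcal CE,\chi E']-[\mathcal CE',\chi E].$$

**Proposition 11.** *For $\operatorname{Re}\lambda>0$, the operator $A_0(\lambda):\mathcal X_0\to Y_0^2$ is injective and Fredholm of index $-1$.*

*Proof.* Replace $V_0$ by $\kappa V_0$, with $0\le\kappa\le1$. The proof of Lemma 10(b), with $B_0^\kappa$ in place of $B_*^1$, shows that a weakly null sequence whose images tend to zero is norm null. So the operator is semi-Fredholm for each $\kappa$. At $\kappa=0$ its index is $-1$ by (T), since $\mathcal X_0$ has codimension one in $X_0^2$. The index is therefore $-1$ at $\kappa=1$.

Suppose $A_0(\lambda)U=0$. Write $U=U_++U_-$, where $U_+=(v,\varphi)$ consists of the even part of $u$ and the odd part of $\phi$. By parity,
$$A_0(0)U_\pm=-\lambda q_0^{-2}U_\mp. \tag{6.1}$$
For $\rho>0$, the pair $Z(x)=\overline{U(\rho x)}$ satisfies the same equations with $\lambda'=\rho^{1/3}\bar\lambda$. Put
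$$\alpha_1=[q_0^{-2}U_-,Z_+],\qquad \alpha_2=[q_0^{-2}U_+,Z_-].$$
The identities $\mathfrak w(U_\pm,Z_\pm)=0$ give $\lambda\alpha_1=\lambda'\alpha_2$ and $\lambda\alpha_2=\lambda'\alpha_1$. For $\rho\ne1$ we have $\lambda^2\ne\lambda'^2$, so $\alpha_1=0$. By (6.1),
$$\big[A_0(0)U_+,\ \overline{U_+(\rho\,\cdot)}\big]=0\qquad\text{for all }\rho\ne1. \tag{6.2}$$

Both $v$ and $\varphi$ lie in $X_0$ and vanish at $0$. By Hardy's inequality they belong to $\mathcal L_{1/6}\cap\mathcal L_{-1/6}$. So their Mellin transforms lie in the Hardy space of the strip $|\operatorname{Re}s|<1/6$. In this strip define the holomorphic function
$$Q(s)=\Big(s\hat\varphi(s)+\frac{\hat v(s)}{\sqrt3}\Big)\overline{\hat v(-\bar s)}+\Big(s\cot\frac{\pi s}2\,\hat\varphi(s)-s\hat v(s)\Big)\overline{\hat\varphi(-\bar s)} .$$
Its boundary values on $\operatorname{Re}s=1/6$ are integrable. By Parseval's formula, (6.2) says that
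$$\int_{\operatorname{Re}s=1/6}Q(s)\rho^{-s}ds=0\qquad(\rho\ne1).$$
Hence the nontangential limits of $Q$ vanish almost everywhere on that line. By the Luzin–Privalov uniqueness theorem, $Q\equiv0$.

At $s=iy$ this reads
$$\frac1{\sqrt3}|\hat v|^2+y\coth\frac{\pi y}2\,|\hat\varphi|^2+iy\big(\hat\varphi\,\overline{\hat v}-\hat v\,\overline{\hat\varphi}\big)=0.$$
This Hermitian form has determinant $\frac1{\sqrt3}y\coth\frac{\pi y}2-y^2$, so it is positive definite for $|y|<\mu$. Thus $\hat v$ and $\hat\varphi$ vanish on a segment, and $U_+=0$. By (6.1), $U_-=0$. ∎

**Lemma 12.** *The form $\mathfrak w$ is nondegenerate on $\mathcal E$, and $E^{\rm in}\ne0$.*

*Proof.* Since $u^{\rm in}(0)=1$, there is a real even $b\in C_c^\infty$ with $\int b\,u^{\rm in}=1$. Let $Z$ be the solution in Lemma 9 for this $b$ and $a=0$, and let $E'$ be its asymptotic part. Put
$$U^\epsilon=U^{\rm in}(\cdot/\epsilon^3),\qquad Z^\epsilon=Z(\cdot/\epsilon^3).$$
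The operator $A_*^\epsilon(0)$ of the rescaled wave is symmetric on the test functions $\chi U^\epsilon$ and $\chi Z^\epsilon$. For small $\epsilon$ this gives
$$[\mathcal CU^\epsilon,\chi Z^\epsilon]-[\mathcal CZ^\epsilon,\chi U^\epsilon]=\int b\,u^{\rm in}=1.$$
Let $\epsilon=\gamma^{-2n}\to0$. These dilations fix $E_\pm$, so $U^\epsilon\to E^{\rm in}$ and $Z^\epsilon\to E'$ boundedly and almost everywhere. By (C), $\mathfrak w(E^{\rm in},E')=1$. Both assertions follow, since $\dim\mathcal E=2$. ∎

**Proposition 13.** *There is a constant $\zeta\in\mathbb C\setminus\{0\}$ such that, for $\operatorname{Re}\lambda>0$, the kernel of $A_0(\lambda)$ in $\mathcal D$ is spanned by an element with singular part*
$$E_\lambda^{\rm out}=\zeta\lambda^{3i\mu}E_++\bar\zeta\lambda^{-3i\mu}E_-.$$

*Proof.* By Proposition 11, the index on $\mathcal D$ is $1$, and an element of the kernel is determined by its singular part. The form $\mathfrak w$ vanishes on the kernel, so by Lemma 12 the kernel has dimension at most one. Hence its dimension is exactly one, and $A_0(\lambda)$ is onto. The kernel therefore depends holomorphically on $\lambda$.

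At $\lambda=1$ it has a real generator $U$, whose singular part defines $\zeta$. For $\lambda>0$ it is spanned by $U(\lambda^3x)$, which has the stated singular part. Analytic continuation gives the result for all $\lambda$ in the half-plane. ∎

## 7. Proofs of Theorems 1 and 3

Dilations act on the real elements of $\mathcal E$ by rotations. Both $E^{\rm in}$ and $E_1^{\rm out}$ are real and nonzero. We may therefore **define $\sigma>0$** by requiring that
$$E:=E^{\rm in}(\cdot/\sigma^3)\quad\text{be a multiple of}\quad E_1^{\rm out}.$$
Then, for a constant $c_1\neq0$,
$$\mathfrak w(E_\lambda^{\rm out},E)=c_1\sin(3\mu\log\lambda). \tag{7.1}$$

**Proof of Theorem 1.** Suppose that no $M$ works. Take counterexamples with $M\to\infty$, and rescale each so that $\Lambda_{j_n}=1$. Then $L_n\to\infty$, and the crest speeds are $\epsilon_n=\sigma\gamma^{-j_n}\to0$. Put
$$U^n=(u^n,\phi^n)=(-1)^{j_n}U^{\rm in}(\cdot/\epsilon_n^3).$$
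Since $\gamma^{3i\mu}=-1$, we have $U^n\to E$ boundedly and almost everywhere.

*Step 1: the crest mode has a bounded residual.* We have
$$A_n(\lambda)(\chi U^n)=\mathcal CU^n+\lambda q_n^{-2}\chi U^n+\big(-R_n(\chi\phi^n),\ (V_n-V_*^{\epsilon_n})\chi u^n\big).$$
The last pair tends to zero in $Y_n^2$. For its first component this is (3.4). By (2.5), the squared norm of its second component is at most
$$CL_n^{-1/2}\int_{\operatorname{supp}\chi}|x|^{-5/6}dx.$$
By (C) and (3.3), $A_n(\lambda)(\chi U^n)$ is thus bounded in $Y_n^2$ and converges in distributions to $A_0(\lambda)(\chi E)$.

*Step 2: reduction to a scalar equation.* We use a standard Grushin reduction. Fix $\lambda_0$ with $\operatorname{Re}\lambda_0>0$. By Proposition 11, there is $F\in C_c^\infty(\mathbb R\setminus\{0\})^2$ outside $A_0(\lambda_0)\mathcal X_0$. The operator
$$G_0(\lambda):\mathcal X_0\times\mathbb C\to Y_0^2,\qquad (W,z)\mapsto A_0(\lambda)W-zF$$
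is then invertible for $\lambda$ in a small closed disc $\mathbb D$ about $\lambda_0$. Define $G_n(\lambda)$ in the same way on $\mathcal X_n\times\mathbb C$.

For large $n$, the operators $G_n(\lambda)$, $\lambda\in\mathbb D$, are uniformly bounded below. Otherwise, along a subsequence, there are $\lambda_n\to\lambda$ and unit vectors $(W_n,z_n)$ whose images tend to zero. By Lemma 10(a), a further subsequence has a limit in $\ker G_0(\lambda)=\{0\}$. Lemma 10(b) then gives $\|W_n\|+|z_n|\to0$, a contradiction.

By Lemma 10(c), $G_n(\lambda)$ has index zero. So it is invertible, with uniformly bounded inverse. There is therefore a unique solution $W_n(\lambda)\in\mathcal X_n$, $z_n(\lambda)\in\mathbb C$ of
$$A_n(\lambda)\big(\chi U^n+W_n(\lambda)\big)=z_n(\lambda)F. \tag{7.2}$$
It is holomorphic in $\lambda$, and uniformly bounded by Step 1. Since $u^n(0)\ne0$, we have $X_n^2=\mathcal X_n\oplus\mathbb C\chi U^n$. Hence the eigenvalues in $\mathbb D$ are exactly the zeros of $z_n$, and each eigenspace is spanned by $U=\chi U^n+W_n(\lambda)$.

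A simple zero gives a simple eigenvalue. Indeed, suppose $A_n(\lambda)Z=q_n^{-2}U$. Subtracting a multiple of $U$, we may take $Z\in\mathcal X_n$. Differentiating (7.2) gives $G_n(\lambda)(\partial_\lambda W_n+Z,\ \partial_\lambda z_n)=0$, so $\partial_\lambda z_n=0$.

*Step 3: the limit.* For $E'\in\mathcal E$, let $z(\lambda;E')$ be the unique number such that
$$A_0(\lambda)(\chi E'+W)=z(\lambda;E')F$$
for some $W\in\mathcal X_0$. By Step 1, Lemma 10(a) and uniqueness, $z_n(\lambda)\to z(\lambda;E)$ pointwise. By Vitali's theorem the convergence is locally uniform in the interior of $\mathbb D$.

The linear functional $z(\lambda;\cdot)$ is holomorphic in $\lambda$. By Proposition 13, its kernel is exactly $\mathbb CE_\lambda^{\rm out}$. The same is true of $\mathfrak w(E_\lambda^{\rm out},\cdot)$. By (7.1),
$$z(\lambda;E)=c_2(\lambda)\sin(3\mu\log\lambda),$$
where $c_2$ is holomorphic and nowhere zero. The zeros of the sine in the right half-plane are the simple zeros $\gamma^m$, $m\in\mathbb Z$.

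Cover $\{\gamma^{-1/2}\le|\lambda|\le\gamma^{1/2},\ |\arg\lambda|\le\vartheta\}$ by the interiors of finitely many such discs. By Hurwitz's theorem, for large $n$ this set contains exactly one eigenvalue, which is simple and tends to $1$.

If $\xi\in\{0,\pi\}$ or $P=\infty$, the set of eigenvalues is invariant under complex conjugation. The unique eigenvalue is then real. This contradicts the choice of the counterexamples. ∎

**Proof of Theorem 3.** Let $\lambda\ne0$ be an eigenvalue with $|\arg\lambda|\le\vartheta$. By Fourier analysis in $t$, the second equation in (1.1) and (3.2) give
$$\|\phi'\|_Y\le C_\vartheta\|Vu\|_Y\le C_\vartheta q_c^{-1}\|u\|_{L^2(dt)}.$$
The first equation and Lemma 7 give
$$\operatorname{Re}\lambda\,\|u\|_{L^2(dt)}\le C\|\phi'\|_Y.$$
Since $u=0$ would force $\phi=0$, we obtain $|\lambda|\le C_\vartheta/q_c$.

For $\Omega_*$ we have $q\to\infty$ as $|x|\to\infty$, so $V_*:X_*\to Y_*$ is compact by (3.2). By (T), the bound just proved, and the analytic Fredholm theorem, $\Sigma_*$ is discrete. Theorem 1 with $L=\infty$ provides the eigenvalues $\sigma_j$.

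Now rescale the given waves to $q_c=1$, so that Case II of Section 5 applies. By Lemma 10(a) and (b), on every compact subset of $\{\operatorname{Re}\lambda>0\}\setminus\Sigma_*$ the operators $A_n(\lambda)$ are uniformly bounded below for large $n$. So all limit points of eigenvalues in the half-plane lie in $\Sigma_*$.

Conversely, let $\mathbb D$ be a small closed disc that meets $\Sigma_*$ only at its centre $\lambda_0$. Suppose that, along a subsequence, $\mathbb D$ contains no eigenvalue of $A_n$. By Lemma 10(c), $A_n(\lambda)^{-1}$ is holomorphic on $\mathbb D$. It is uniformly bounded on $\partial\mathbb D$, and hence at $\lambda_0$ by the maximum principle.

For $U\in C_c^\infty(\mathbb R)^2$, (2.5) and (3.4) allow us to pass to the limit and obtain
$$\|U\|_{X_*^2}\le C\|A_*(\lambda_0)U\|_{Y_*^2}.$$
By density, this contradicts $\lambda_0\in\Sigma_*$. So every point of $\Sigma_*$ is a limit of eigenvalues. The uniqueness in Theorem 1 then gives $q_c\lambda_j\to\sigma_j$ for each fixed large $j$. ∎
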